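\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbf G_{n,m}}
\newcommand{\X}{\mathbb X}
\newcommand{\K}{\mathbb K}
\newcommand{\U}{\mathbb U}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\ep}{\varepsilon}
\newcommand{\avint}{\mathop{\rlap{$\,-$}\!\int}\nolimits}

\begin{document}
\title[Bernstein type theorems beyond graphs]{The Gauss image of complete submanifolds and Bernstein type theorems beyond graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete immersed hypersurface of constant mean curvature in $\R^{n+1}$ whose Gauss map omits a neighborhood of a closed half-equator is a hyperplane. We prove this in every dimension, with no assumption on volume growth or properness, and obtain the corresponding theorem in arbitrary codimension. For submanifolds with parallel mean curvature and Euclidean volume growth we show more: any strictly convex function near the closure of the Gauss image forces flatness. The proofs rest on a Caccioppoli inequality that holds for Gauss maps but not for general harmonic maps.
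\end{abstract}
\maketitle

\section{Introduction}

Let $X:M^n\to\R^{n+m}$, with $n\ge2$ and $m\ge1$, be a connected oriented immersed submanifold with parallel mean curvature and second fundamental form $B$. Its Gauss map $\gamma:M\to\G$ into the Grassmann manifold of oriented $n$-planes is harmonic, by Ruh-Vilms \cite{rv}. In its geometric form, the Bernstein problem asks which restrictions on $\gamma(M)$ force a complete $M$ to be an affine plane.

For surfaces there are answers that require nothing of $M$ except completeness. They begin with Osserman's solution of Nirenberg's conjecture \cite{o} and include the theorems of Chern-Osserman \cite{co} and Hoffman-Osserman-Schoen \cite{hos}. In higher dimensions the model is Moser's theorem \cite{mo} on hypersurfaces of bounded slope. It was carried over to higher codimension by Hildebrandt-Jost-Widman \cite{hjw}, Jost-Xin \cite{jx} and Wang \cite{w}; see \cite{djx} for later developments. Jost-Xin-Yang \cite{jxy13} found that the slope $v$ satisfies $\Delta v\ge K_0|B|^2$ as long as $v\le\beta_0<3$, and deduced flatness. In all these results $M$ is a graph.

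Functions satisfying such an inequality exist on much larger parts of $\G$, where $M$ need not be a graph. For $m=1$, Jost-Xin-Yang \cite{jxy12} constructed strictly convex functions on all compact subsets of the complement of a closed half-equator in $S^n$, and in \cite{jxy16} they treated analogous regions for $m\ge2$. To draw conclusions about $M$, they had to assume control of its volume growth and a Poincar\'e inequality. Ding \cite{d} removed the Poincar\'e inequality for embedded minimal hypersurfaces and the half-equator, keeping Euclidean volume growth. An earlier theorem of Solomon \cite{so} in the same direction requires $M$ to minimize area.

Such hypotheses cannot be avoided within the general theory of harmonic maps. For $n\ge3$ the catenoid has Euclidean volume growth and carries nonconstant bounded harmonic functions. So even for the target $\R$ there is no Liouville theorem. We shall show that Gauss maps behave better.

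Let $\X$ be an open subset of $\G$ or, more generally, a manifold with a local diffeomorphism $\iota:\X\to\G$ and the induced metric. Let $\K\subset\X$ be compact. We say that $M$ has \emph{Gauss image in $\K$} if $\gamma$ has a continuous lift with values in $\K$, which we again call $\gamma$. A function $F\in C^\infty(\X)$ is \emph{strongly subharmonic on $\K$} if there is $K_0>0$ such that
\begin{equation}\label{ss}
\Delta(F\circ\gamma)\ge K_0|B|^2
\end{equation}
on all submanifolds with parallel mean curvature and Gauss image in $\K$. Every function with positive definite Hessian on $\K$ is an example.

We say that $M$ has \emph{Euclidean volume growth} if $X$ is proper and $\Vol\{|X|<R\}=O(R^n)$. For an $(n-1)$-dimensional subspace $E\subset\R^{n+m}$ we put
\[
\U_E=\{P\in\G:\ \text{the orthogonal projection }P\to E\text{ is onto}\}.
\]
The complement of $\U_E$ has codimension two.

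\begin{thm}\label{main}
Suppose that there is a strongly subharmonic function on $\K$. Let $M$ be complete, with parallel mean curvature and Gauss image in $\K$. Then $M$ is an affine $n$-plane in each of the following cases:
\begin{enumerate}
\item[(a)] $M$ has Euclidean volume growth;
\item[(b)] $\iota(\K)\subset\U_E$ for some $E$.
\end{enumerate}
In case {\rm(b)} there is also a local estimate. Without assuming completeness, $|B|(q)\le C(\K)/R$ whenever the closed intrinsic ball of radius $R$ about $q$ is compact.
\end{thm}

Case (a) imposes no further condition on $\K$, and case (b) imposes none on $M$. Case (b) covers the half-equator.

\begin{thm}\label{hyp}
Let $M$ be a complete immersed hypersurface in $\R^{n+1}$ which is minimal or has constant mean curvature. If its unit normal omits a neighborhood of $\{\nu\in S^n:\nu_n=0,\ \nu_{n+1}\le0\}$, then $M$ is a hyperplane.
\end{thm}

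For general codimension, let $\epsilon_1,\dots,\epsilon_{n+m}$ be an orthonormal basis, and let $w(P,Q)$ be the inner product of the unit $n$-vectors of $P$ and $Q$. Put
\[
P_\phi=\epsilon_1\wedge\dots\wedge\epsilon_{n-1}\wedge(\cos\phi\,\epsilon_n+\sin\phi\,\epsilon_{n+1}),\qquad
\zeta=w(\cdot,P_0)+i\,w(\cdot,P_{\pi/2}).
\]

\begin{thm}\label{high}
Let $M$ be complete with parallel mean curvature. Assume $\inf|\zeta\circ\gamma|>\frac13$, or merely $\inf|\zeta\circ\gamma|>0$ if $m=1$. If $\zeta\circ\gamma$ has a bounded continuous argument, then $M$ is an affine $n$-plane.
\end{thm}

Even for graphs this goes beyond \cite{jxy13}, because the slope is allowed to be unbounded.

\begin{cor}\label{graph}
Let the graph of a smooth map $f:\R^n\to\R^m$ have parallel mean curvature. If, for some $\beta_0<3$,
\[
\Delta_f:=\big[\det(I+Df^TDf)\big]^{\frac12}\le\beta_0\Big[1+\Big(\frac{\partial f^1}{\partial x^n}\Big)^2\Big]^{\frac12},
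\]
then $f$ is affine linear.
\end{cor}

The main observation is the following. On a minimal submanifold, the flux form $*d(F\circ\gamma)$ becomes exact when its coefficients are frozen. This turns \eqref{ss} into a Caccioppoli inequality for $\gamma$, centered at any finite set of planes. In case (a), that inequality replaces the Poincar\'e inequality. In case (b), we show that the part of $M$ where $F\circ\gamma$ is almost maximal forms a single sheet, however the rest of $M$ may be folded. We then apply the inequality on this sheet.

\section{Geometry of Grassmann manifolds}

The tangent space of $\G$ at $P$ is $\operatorname{Hom}(P,P^\perp)$, and $d\gamma(V)=B(V,\cdot)$. Thus $|d\gamma|=|B|$. If the mean curvature $H=\operatorname{tr}B$ is parallel, then for $f\in C^\infty(\X)$
\begin{equation}\label{comp}
\Delta(f\circ\gamma)=\sum_i\Hess f\big(d\gamma(e_i),d\gamma(e_i)\big).
\end{equation}
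In particular $|\Delta(f\circ\gamma)|\le C_f|B|^2$ when the Gauss image is in $\K$.

Below, $I$ runs through the increasing multi-indices of length $n-2$ in $\{1,\dots,n+m\}$, and $dX^I$ is the corresponding closed form on $M$.

\begin{lem}\label{null}
For every $F\in C^\infty(\X)$ there are smooth $1$-forms $\alpha_I$ on $\X$ such that
\begin{equation}\label{flux}
*d(F\circ\gamma)=\sum_I\gamma^*\alpha_I\wedge dX^I
\end{equation}
on every minimal submanifold whose Gauss map lifts to $\X$.
\end{lem}

\begin{proof}
Let $\xi\in\X$ lie over $P$. Let $e_i$ be an oriented orthonormal basis of $P$, put $e^i=\langle e_i,\cdot\rangle$ and $\omega=e^1\wedge\dots\wedge e^n$, and let $c\in\operatorname{Hom}(P,P^\perp)$ be the gradient of $F$ at $\xi$. For $L\in T_\xi\X$ define
\[
\alpha(L)=\sum_{i,l}\langle ce_l,Le_i\rangle\; e_l\lrcorner\,(e_i\lrcorner\,\omega)\ \in\Lambda^{n-2}(\R^{n+m})^*.
\]
This does not depend on the basis. Let $\alpha_I$ be the components of $\alpha$. Since
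\[
e^k\wedge\big(e_l\lrcorner\,(e_i\lrcorner\,\omega)\big)=\delta_{kl}\,e_i\lrcorner\,\omega-\delta_{ki}\,e_l\lrcorner\,\omega,
\]
the right hand side of \eqref{flux} equals
\[
\sum_{i,l}\langle ce_l,B(e_l,e_i)\rangle\, e_i\lrcorner\,\omega-\sum_l\langle ce_l,H\rangle\, e_l\lrcorner\,\omega.
\]
By the symmetry of $B$, the first sum is $\sum_ie_i(F\circ\gamma)\,e_i\lrcorner\,\omega=*d(F\circ\gamma)$. The second sum vanishes.
\end{proof}

The hypothesis in case (b) enters through the usual fibration argument for submersions, compare \cite{he}. Let $x:M\to E$ be the $E$-component of $X$.

\begin{lem}\label{fib}
Let $M$ be complete and simply connected, with Gauss image in a compact subset of $\U_E$. There is $A\ge1$ with the following property. For each $x_0\in E$, the fiber $\Gamma=x^{-1}(x_0)$ is diffeomorphic to $\R$, and there is a diffeomorphism $T:E\times\Gamma\to M$ with
\begin{equation}\label{transport}
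x(T(a,q))=x_0+a,\qquad |X(T(a,q))-X(q)|\le A|a|.
\end{equation}
\end{lem}

\begin{proof}
For $a\in E$ let $V_a$ be the vector field on $M$ orthogonal to $\ker dx$ with $dx(V_a)=a$. By compactness $|V_a|\le A|a|$, so $V_a$ has a complete flow. Let $T(a,\cdot)$ be its time one map. Then \eqref{transport} holds. The inverse of $T$ is obtained by flowing $q'\in M$ backwards along $V_{x(q')-x_0}$. Hence $\Gamma$ is a connected and simply connected $1$-manifold.
\end{proof}

\section{Subharmonic functions}

We use the following result of Jost-Xin-Yang \cite[Theorem 3.1]{jxy13}. \emph{Let $M$ have parallel mean curvature, let $P\in\G$ and $v=1/w(\gamma,P)$. At every point where $0<v\le\beta_0<3$,}
\begin{equation}\label{jxy}
\Delta v\ge K_0|B|^2,\qquad K_0=K_0(\beta_0)>0.
\end{equation}
Their convention $n\ge\max(m,3)$ is harmless, since $M$ may be multiplied by a Euclidean factor. For $m=1$ we have $\Delta w=-|B|^2w$, so \eqref{jxy} holds with $K_0=1$ wherever $v>0$.

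The next construction, which sweeps out a region by level sets of the functions $w(\cdot,P_\phi)$, comes from \cite{jxy12,jxy16}. We give the proof because we allow the angle to range over any bounded interval.

\begin{pro}\label{slit}
Let $\frac13<c<r_0\le1$, or $0<c<r_0\le1$ if $m=1$, and let $\theta_0>0$. Put
\[
\X=\{(P,\theta)\in\G\times\R:\ \zeta(P)=re^{i\theta}\text{ with }r>c\},\qquad
\K=\{r\ge r_0,\ |\theta|\le\theta_0\}.
\]
Then there is a strongly subharmonic function on $\K$. Moreover $\X$ lies over $\U_E$, where $E=\operatorname{span}(\epsilon_1,\dots,\epsilon_{n-1})$.
\end{pro}

\begin{proof}
We have $w(P,P_\phi)=r\cos(\theta-\phi)$. So $P$ projects isomorphically onto $P_\theta\supset E$, which proves the last assertion.

Put $\Phi=\theta-\arccos(c/r)$ and $b=\sqrt{r^2-c^2}$. Then
\[
w(\cdot,P_\phi)=c\cos(\Phi-\phi)-b\sin(\Phi-\phi).
\]
Regard these as functions on $M$. Fix $q\in M$ and take for $\phi$ the constant $\Phi(q)$. The function $v=1/w(\gamma,P_\phi)$ equals $1/c$ at $q$, and there
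\[
c^2K_0|B|^2\le c^2\Delta v=b\,\Delta\Phi+2\nabla b\cdot\nabla\Phi+\Big(c+\frac{2b^2}c\Big)|\nabla\Phi|^2.
\]
On $\K$ we have $\sqrt{r_0^2-c^2}\le b\le1$ and $|\nabla b|\le C|B|$. Hence $\Delta\Phi\ge K_1|B|^2-C_1|\nabla\Phi|^2$ with positive constants $K_1$ and $C_1$. The function $F=e^{C_1\Phi}$ therefore satisfies \eqref{ss}.
\end{proof}

From now on $F$ is strongly subharmonic on a compact set $\K$, and $M$ is complete, with parallel mean curvature and Gauss image in $\K$. We write $M_r(a)=\{|X-a|<r\}$ and $M_r=M_r(0)$, where $0\in X(M)$.

We shall use the Omori-Yau principle \cite{y}: on a complete manifold with Ricci curvature bounded below, every $C^2$ function $f$ that is bounded above has a maximizing sequence $q_j$ with $\limsup\Delta f(q_j)\le0$. By the Gauss equation it applies when $|B|$ is bounded.

\begin{lem}\label{minimal}
If $M$ has Euclidean volume growth, or if $|B|$ is bounded, then $M$ is minimal.
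\end{lem}

\begin{proof}
The length of $H$ is constant and $|B|^2\ge|H|^2/n$. If $|B|$ is bounded, apply the Omori-Yau principle to $F\circ\gamma$.

In the other case, multiply \eqref{ss} by $\varphi^2$ and integrate by parts to get $\int|B|^2\varphi^2\le C\int|\nabla\varphi|^2$. Thus $|H|^2\Vol(M_R)\le CR^{-2}\Vol(M_{2R})$. This contradicts polynomial volume growth unless $H=0$.
\end{proof}

\section{Curvature estimates}\label{s4}

In this section $M$ is minimal and has Euclidean volume growth. The monotonicity formula gives a constant $\Theta$ such that
\begin{equation}\label{ahlfors}
\omega_nr^n\le\Vol(M_r(a))\le\Theta r^n\qquad\text{for }a\in X(M),\ r>0.
\end{equation}
We embed $\X$ smoothly in some $\R^N$ and regard $\gamma$ as a map into $\R^N$. Its Euclidean gradient is bounded by $C|B|$.

\begin{lem}\label{cacc}
If $S\subset\R^N$ is nonempty and has at most $Q$ points, then for $\varphi\in C_c^\infty(M)$
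\[
\int_M|B|^2\varphi^2\le C\int_M\dist(\gamma,S)^2|\nabla\varphi|^2,
\]
where $C$ depends on $Q$ but not otherwise on $S$.
\end{lem}

\begin{proof}
Extend the forms of Lemma \ref{null} from a neighborhood of $\K$ in $\X$ to compactly supported smooth forms on $\R^N$. Fix $I$, write $\alpha=\alpha_I$, and let $L$ be its Lipschitz constant. We shall find a $C^1$ function $\Xi=\Xi_I$ on $\R^N$ with
\begin{equation}\label{whitney}
|\alpha-d\Xi|\le C(Q)\dist(\cdot,S).
\end{equation}

Enumerate $S$ as $s_1,s_2,\dots$. Put $\Xi(s_1)=0$ and $\Xi(s_j)=\Xi(s')+\alpha(s')(s_j-s')$, where $s'$ is a point nearest to $s_j$ among its predecessors. Suppose that
\begin{equation}\label{jet}
|\Xi(s)-\Xi(\tilde s)-\alpha(\tilde s)(s-\tilde s)|\le C_{j-1}|s-\tilde s|^2
\end{equation}
for all predecessors $s,\tilde s$ of $s_j$. For any predecessor $\tilde s$ we have $|s_j-s'|\le|s_j-\tilde s|$ and $|s'-\tilde s|\le2|s_j-\tilde s|$. Hence
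\[
|\Xi(s_j)-\Xi(\tilde s)-\alpha(\tilde s)(s_j-\tilde s)|\le(4C_{j-1}+2L)|s_j-\tilde s|^2.
\]
Exchanging the two points adds at most $L$ to the constant. So \eqref{jet} extends to $s_j$ with $C_j=4C_{j-1}+3L$. By Whitney's extension theorem \cite[Chapter VI]{st}, $\Xi$ extends to $\R^N$ with $d\Xi=\alpha$ on $S$ and with $d\Xi$ Lipschitz, its constant being at most $C(N)(C_Q+L)$. This gives \eqref{whitney}.

The form $\sum_Id(\Xi_I\circ\gamma)\wedge dX^I$ is exact. Therefore \eqref{ss} and \eqref{flux} yield
\begin{align*}
K_0\int|B|^2\varphi^2&\le-\int d(\varphi^2)\wedge\sum_I\gamma^*(\alpha_I-d\Xi_I)\wedge dX^I\\
&\le C\int\dist(\gamma,S)\,|B|\,|\varphi|\,|\nabla\varphi|.
\end{align*}
Now apply the Cauchy-Schwarz inequality.
\end{proof}

The Poincar\'e inequality may fail on $M$, but it does hold if several medians are allowed in place of one. Inequalities of this kind are due to Menne \cite{me}. We prove the version that we need. Put $\sigma=\frac{2n}{n+1}\in(1,2)$.

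\begin{lem}\label{poin}
There are constants $Q$ and $C$ such that, for all $a\in X(M)$ and $r>0$, some set $S\subset\R^N$ with at most $Q$ points satisfies
\[
\avint_{M_r(a)}\dist(\gamma,S)^2\le Cr^2\Big(\avint_{M_{2r}(a)}|B|^\sigma\Big)^{2/\sigma}.
\]
\end{lem}

\begin{proof}
We drop $a$ from the notation. Let $C_S$ be the constant in the Michael-Simon inequality $\|g\|_{n/(n-1)}\le C_S\|\nabla g\|_1$ for compactly supported Lipschitz functions on minimal submanifolds \cite{ms}. Choose $\ep_1>0$ with $4C_S\sum_{k\ge0}(2^{-k}\ep_1)^{1/n}\le1$. We claim that if $f\ge0$ is locally Lipschitz and $\Vol(\{f>0\}\cap M_{2r})\le\ep_1r^n$, then
\begin{equation}\label{small}
\int_{M_r}f^2\le Cr\,\|\nabla f\|^2_{L^\sigma(M_{2r})}.
\end{equation}

Take any $\Lambda>\|\nabla f\|_{L^\sigma(M_{2r})}$. Put $V_k=2^{-k}\ep_1r^n$, $r_0=2r$, $t_0=0$ and
\[
r_{k+1}=r_k-4C_SV_k^{1/n},\qquad t_{k+1}=t_k+4C_S\Lambda V_k^{1/n-1/\sigma}.
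\]
Then $r_k\ge r$ for all $k$. Suppose that $\Vol(\{f>t_k\}\cap M_{r_k})\le V_k$. Apply the Michael-Simon inequality to the product of $\min\{(f-t_k)_+/(t_{k+1}-t_k),1\}$ and the linear cut-off between $M_{r_{k+1}}$ and $M_{r_k}$. With H\"older's inequality we get
\[
\Vol(\{f>t_{k+1}\}\cap M_{r_{k+1}})^{1-1/n}\le\tfrac14V_k^{1-1/n}+\tfrac14V_k^{1-1/n}.
\]
So the volume bound holds for all $k$ by induction. Since $1/n-1/\sigma<0$, we have $t_k\to\infty$ and $t_{k+1}\le C\Lambda V_k^{1/n-1/\sigma}$. Hence
\[
\int_{M_r}f^2\le\sum_kt_{k+1}^2V_k\le C\Lambda^2\sum_kV_k^{1/n}\le C\Lambda^2r,
\]
which proves \eqref{small}.

For each component $\gamma^l$, take quantiles of its distribution on $M_{2r}$. This gives a nonempty set $Y_l\subset\R$ with at most $1+2^n\Theta/\ep_1$ points, such that $\Vol(\{\gamma^l\in J\}\cap M_{2r})\le\ep_1r^n$ for each component $J$ of $\R\setminus Y_l$. Apply \eqref{small} to the functions $\dist(\gamma^l,Y_l)1_{\{\gamma^l\in J\}}$ and sum over $J$ and $l$. In view of \eqref{ahlfors}, the set $S=Y_1\times\dots\times Y_N$ has the required property.
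\end{proof}

\begin{thm}\label{gehring}
There are $\ep>0$, $\lambda\ge1$ and $C$ such that for all $R>0$
\[
\Big(\avint_{M_R}|B|^{2+\ep}\Big)^{\frac2{2+\ep}}\le C\avint_{M_{\lambda R}}|B|^2.
\]
\end{thm}

\begin{proof}
As in Giaquinta-Modica \cite{gm}, the two lemmas combine to a reverse H\"older inequality
\[
\Big(\avint_{M_r(a)}|B|^2\Big)^{1/2}\le C\Big(\avint_{M_{4r}(a)}|B|^\sigma\Big)^{1/\sigma}
\]
for all $a\in X(M)$ and $r>0$. Give $X(M)$ the Euclidean distance and the image of the volume measure. By \eqref{ahlfors} it is a complete doubling space. By analyticity, all sheets through almost every point coincide locally, so $|B|$ is defined almost everywhere on this space. Gehring's lemma for doubling spaces \cite[Theorem 3.22]{bb} states that the exponent on the left of such an inequality can be increased slightly, at the cost of enlarging the constant and the ball on the right by fixed factors. H\"older's inequality then gives the assertion.
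\end{proof}

\section{A Gauss image shrinking property}\label{s5}

In this section we assume nothing about volume. Instead, $M$ is complete, simply connected and minimal, $|B|$ is bounded, and $\iota(\K)\subset\U_E$.

Let $\xi_0$ be a maximum point of $F$ on the closure of $\gamma(M)$. Choose a smooth function $F_1\ge0$ on $\X$ that vanishes only at $\xi_0$, and put
\[
\Psi=\frac2{K_0}\big(F(\xi_0)-F+\ep F_1\big),\qquad\psi=\Psi\circ\gamma.
\]
By \eqref{comp}, for small $\ep>0$ we have
\begin{equation}\label{psi}
\Delta\psi\le-|B|^2,\qquad\inf_M\psi=0,\qquad\gamma\to\xi_0\ \text{ uniformly as }\psi\to0.
\end{equation}

The plane $\iota(\xi_0)$ meets $E^\perp$ in a line. Let $e$ be a unit vector spanning this line, and put
\[
t=\langle X,e\rangle,\qquad\pi=(x,t):M\to E\times\R=\R^n.
\]
Then $\iota(\xi_0)$ is the graph of a matrix $Z_0$ over $\R^n$. We identify a neighborhood of $\xi_0$ with a closed ball $\mathbb V$ of matrices centered at $Z_0$, and fix $\delta>0$ such that $\gamma\in\mathbb V$ on $\{\psi<\delta\}$. On this set $\pi$ is a local diffeomorphism, and the singular values of $d\pi$ are bounded below by some $\kappa>0$.

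We begin with a barrier. Fix a fiber $\Gamma=x^{-1}(x_0)$, and let $T$ and $A$ be as in Lemma \ref{fib}. Given $t_0\in\R$, $\ell>0$ and a choice of sign, put
\[
\tau=\pm(t-t_0)/\ell,\qquad\rho=A|x-x_0|/\ell.
\]
For $s\in\Gamma$ let $\Sigma_s=T(E\times\{s\})$. By \eqref{transport},
\begin{equation}\label{section}
|\tau-\tau(s)|\le\rho\qquad\text{on }\Sigma_s.
\end{equation}

\begin{lem}\label{barrier}
There is $c=c(n,A,\kappa)\in(0,1)$ with the following property. Let $J\subset\Gamma$ be a closed interval, possibly unbounded, on which $\tau\le1$, and let $W=T(E\times J)$. Let $f=\tau-k\rho^2$ with $1\le k\le28$, and let $|\beta|\le1$ and $0<h\le\delta$. If $\psi\ge h$ on $\partial W\cap\{f>\beta\}$, then $\psi\ge ch$ on $W\cap\{f\ge\beta+\frac14\}$.
\end{lem}

\begin{proof}
On $W$ we have $f\le1+\rho-\rho^2\le\frac54$. Since $M$ is minimal, $\Delta f\ge-56nA^2\ell^{-2}$. Where $\psi<\delta$ we have $|\nabla f|\ge\kappa/\ell$, because $|\partial f/\partial t|=1/\ell$. Put $\Lambda=1+56nA^2\kappa^{-2}$ and
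\[
b=he^{-3\Lambda}\big(e^{\Lambda(f-\beta)}-1\big).
\]
Then $b<h$ on $W$, and $b\le\psi$ on $\partial W$. At a point of $W$ where $b>\psi$, we have $\psi<\delta$ and $f>\beta$, and therefore
\[
\Delta(b-\psi)\ge c_0:=he^{-3\Lambda}\Lambda\kappa^2\ell^{-2}>0.
\]

For $\ep'>0$ put $g=(b-\psi-\ep')_+^3$ on $W$ and $g=0$ elsewhere. It vanishes near $\partial W$, so it is a bounded $C^2$ function on $M$, and $\Delta g\ge3c_0g^{2/3}$. The Omori-Yau principle gives $g=0$. Thus $\psi\ge b$ on $W$, and we may take $c=e^{-3\Lambda}(e^{\Lambda/4}-1)$.
\end{proof}

A fold of depth $\ell$ in one fiber persists in all fibers within a distance comparable to $\ell$. The barrier turns this into a lower bound for $\psi$ that does not depend on $\ell$.

\begin{pro}\label{sheet}
Put $\delta_1=c^2\delta$. If $\psi(q)<\delta_1$, then $q$ is the only point of $M$ over $\pi(q)$.
\end{pro}

\begin{proof}
Suppose that there is a second point. It lies on the fiber $\Gamma\cong\R$ through $q$. Put $x_0=x(q)$ and $t_0=t(q)$. Since $\pi$ is a local diffeomorphism at $q$, the function $t-t_0$ on $\Gamma$ has a simple zero at $q$. Let $J_+$ and $J_-$ be the two components of $\Gamma\setminus\{t=t_0\}$ adjacent to $q$. At least one of them is relatively compact. We name them so that
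\[
\ell:=\sup_{J_+}|t-t_0|\le\sup_{J_-}|t-t_0|.
\]
Then $0<\ell<\infty$. Choose the sign in $\tau$ so that $\tau>0$ on $J_+$ and $\tau<0$ on $J_-$. Pick $s_\pm\in J_\pm$ with $\pm\tau(s_\pm)\ge\frac9{10}$.

First apply Lemma \ref{barrier} with $J=\overline{J_+}$, $k=1$, $\beta=\frac14$ and $h=\delta$. The function $\tau$ vanishes at each endpoint of $J$, so $f\le\rho-\rho^2\le\frac14$ on $\partial W$ by \eqref{section}. The boundary condition is therefore empty. On $\Sigma_{s_+}\cap\{\rho\le\frac14\}$ we have $f\ge\frac9{10}-\frac14-\frac1{16}>\frac12$. Hence
\begin{equation}\label{wall}
\psi\ge c\delta\qquad\text{on }\Sigma_{s_+}\cap\{\rho\le\tfrac14\}.
\end{equation}

Next apply the lemma to the interval between $s_-$ and $s_+$, with $k=28$, $\beta=-\frac12$ and $h=c\delta$. On $\Sigma_{s_-}$ we have $f\le-\frac9{10}+\frac14<\beta$. On $\Sigma_{s_+}\cap\{\rho\ge\frac14\}$ we have $f\le1+\rho-28\rho^2\le\beta$. So the boundary condition follows from \eqref{wall}. Since $f(q)=0$, we obtain $\psi(q)\ge c^2\delta$, a contradiction.
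\end{proof}

Consequently $\{\psi<\delta_1\}$ is the graph of a smooth map $u$ over an open set $U\subset\R^n$, with $Du\in\mathbb V$. We regard $\psi$ and $|B|$ as functions on $U$.

For $\delta'<\delta_1$, the set $\{\psi\le\delta'\}\subset U$ is \emph{closed in $\R^n$}. Indeed, $|\nabla\psi|\le C|B|$ is bounded. So there is $d>0$ such that $\psi<\delta_1$ on the intrinsic $d$-ball about any point $q$ with $\psi(q)\le\delta'$. By completeness, all segments from $\pi(q)$ of length less than $\kappa d$ lift to this ball. Thus $U$ contains a uniform neighborhood of $\{\psi\le\delta'\}$, and the claim follows from the continuity of $\psi$ on $U$.

We now truncate the Gauss map. Choose smooth functions $\chi,G:\R\to\R$ as follows:
\begin{itemize}
\item $0\le\chi\le1$, with $\chi(s)=1$ for $s\le\delta_1/4$ and $\chi(s)=0$ for $s\ge\delta_1/2$;
\item $G$ is concave, $G(s)=s$ for $s\le\delta_1/2$, and $G$ is constant for $s\ge3\delta_1/4$.
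\end{itemize}
Define
\[
p=(p',p'')=\big(\chi(\psi)(Du-Z_0),\,1-\chi(\psi)\big),\qquad\bar\psi=G(\psi),\qquad\mu=G'(\psi)|B|^2.
\]
By the closedness just proved, these extend smoothly to $\R^n$ by the constants $(0,1)$, $G(\delta_1)$ and $0$.

For a matrix $Z$ put $a(Z)=\sqrt{\det g}\,g^{-1}$, where $g=I+Z^TZ$. Let $a=a(Du)$ on $U$ and $a=I$ elsewhere. Then $a$ is uniformly elliptic, and $\operatorname{div}(aD\,\cdot)=\sqrt{\det g}\,\Delta$ on $U$. By \eqref{psi} and the concavity of $G$,
\begin{equation}\label{super}
-\operatorname{div}(aD\bar\psi)\ge\mu\qquad\text{on }\R^n.
\end{equation}
Note that the vector fields $aD\bar\psi$ and $aDp$ are smooth on all of $\R^n$.

\begin{lem}\label{trunc}
We have $|Dp|^2\le C\mu$. Moreover there is $\eta>0$ such that, for every constant $p_1=(p_1',p_1'')$ with $|p_1|\le\eta$ and every $\varphi\in C_c^\infty(\R^n)$,
\begin{gather}
\int\mu\varphi^2\le C\int|p-p_1|^2|D\varphi|^2,\label{c1}\\
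\Big|\int a(Z_0+p_1')Dp\cdot D\varphi\Big|\le C\int\big(\mu|\varphi|+|p-p_1|\sqrt\mu\,|D\varphi|\big).\label{c2}
\end{gather}
\end{lem}

\begin{proof}
On $U$ the map $p$ is a smooth function of $\gamma$, and $G'(\psi)=1$ on the support of $Dp$. This gives the first assertion. Together with \eqref{comp} it also gives
\begin{equation}\label{eqp}
|\operatorname{div}(aDp)|\le C\mu.
\end{equation}

Choose $\eta\le\frac18$ such that the ball $|Z-Z_0|\le2\eta$ lies in $\mathbb V\cap\{\Psi<\delta_1/4\}$. Put $Z_1=Z_0+p_1'$ and $U'=\{\psi<\delta_1/4\}$. On $U'$ we have $|Du-Z_1|\le|p-p_1|$. Off $U'$, either $p''\ge\frac14$, or $\chi(\psi)>\frac34$ and $|p'|\ge\frac32\eta$. Therefore
\begin{equation}\label{far}
|p-p_1|\ge\eta/2\qquad\text{off }U'.
\end{equation}
It follows that $|a-a(Z_1)|\le C|p-p_1|$ everywhere, and \eqref{eqp} implies \eqref{c2}.

Apply Lemma \ref{null} to $\Psi$, and write $\alpha_I=A_I(Z)\cdot dZ$ on $\mathbb V$. On the graph of $u$ consider the form
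\[
\Omega=\sum_Id\big(A_I(Z_1)\cdot p'\big)\wedge dX^I.
\]
Since $p'\,d(\varphi^2)$ has compact support in $U$, Stokes' theorem gives $\int d(\varphi^2)\wedge\Omega=0$. Over $U'$ we have
\[
*d\bar\psi-\Omega=\sum_I\big(A_I(Du)-A_I(Z_1)\big)\cdot d(Du)\wedge dX^I.
\]
Elsewhere, both $*d\bar\psi$ and $\Omega$ are bounded by $C\sqrt\mu$. By \eqref{far}, the bound $|{*d\bar\psi}-\Omega|\le C|p-p_1|\sqrt\mu$ holds on the whole graph. Now \eqref{super} gives
\[
\int\mu\varphi^2\le\int d(\varphi^2)\wedge(*d\bar\psi-\Omega)\le C\int|p-p_1|\sqrt\mu\,|\varphi|\,|D\varphi|,
\]
and \eqref{c1} follows.
\end{proof}

Let $D_R(z)$ denote the Euclidean ball in $\R^n$.

\begin{thm}\label{shrink}
There are $\ep_0>0$ and $C$ such that, for all $z\in\R^n$ and $R>0$,
\[
\avint_{D_R(z)}|p|^2\le\ep_0\qquad\Longrightarrow\qquad|p(z)|^2\le C\avint_{D_R(z)}|p|^2.
\]
\end{thm}

\begin{proof}
We use the blow-up argument of Giusti-Miranda \cite{gmi}. For a ball $D_r(z)$, let $p_r$ be the mean of $p$ and let $\mathcal E(r)$ be the mean of $|p-p_r|^2$. We claim that there are $\vartheta\in(0,\frac14)$ and $\ep_2>0$ such that
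\begin{equation}\label{decay}
|p_r|\le\eta,\quad\mathcal E(r)\le\ep_2\qquad\Longrightarrow\qquad\mathcal E(\vartheta r)\le\tfrac14\mathcal E(r).
\end{equation}

Fix $\vartheta$, and suppose that the conclusion fails for balls $D_{r_j}(z_j)$ with means $|p_j|\le\eta$ and with $0<\mathcal E_j\to0$. Put
\[
h_j(y)=\mathcal E_j^{-1/2}\big(p(z_j+r_jy)-p_j\big),\qquad\mu_j(y)=r_j^2\mu(z_j+r_jy).
\]
By \eqref{c1}, $\int_{D_{1/2}}\mu_j\le C\mathcal E_j$. So $h_j$ is bounded in $W^{1,2}(D_{1/2})$. After passing to a subsequence, $h_j\to h$ weakly in this space and strongly in $L^2(D_{1/2})$, and $a(Z_0+p_j')\to a_\infty$. For $\varphi\in C_c^\infty(D_{1/2})$, \eqref{c2} gives
\[
\Big|\int a(Z_0+p_j')Dh_j\cdot D\varphi\Big|\le C_\varphi\,\mathcal E_j^{1/2}\to0.
\]
Hence $h$ solves an elliptic equation with the constant coefficients $a_\infty$, and $\int_{D_{1/2}}|h|^2\le\omega_n$. Its mean square oscillation on $D_\vartheta$ is thus at most $C_1\vartheta^2$, where $C_1$ depends only on $n$ and the ellipticity constants. If $C_1\vartheta^2<\frac14$, this contradicts the strong convergence. So \eqref{decay} holds.

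Let $\ep\le\ep_0$ be the mean of $|p|^2$ on $D_R(z)$. As long as \eqref{decay} applies, we have $\mathcal E(\vartheta^kR)\le4^{-k}\ep$ and
\[
|p_{\vartheta^{k+1}R}-p_{\vartheta^kR}|\le\vartheta^{-n/2}2^{-k}\sqrt\ep.
\]
All these means are then bounded by $(1+2\vartheta^{-n/2})\sqrt\ep$. For small $\ep_0$ the iteration never stops, and we let $k\to\infty$.
\end{proof}

\section{Bernstein type results}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(a)}]
By Lemma \ref{minimal}, $M$ is minimal and Section \ref{s4} applies. Let $\nu_R$ be the image under $\gamma$ of $R^{-n}$ times the volume measure of $M_R$. Put
\[
\mathbf e(R)=R^{2-n}\int_{M_R}|B|^2.
\]
For smooth $f\ge0$ on $\K$ and $R_1<R_2$, the mean value inequality for minimal submanifolds \cite[Proposition 1.15]{cm} reads
\begin{equation}\label{mvi}
\int f\,d\nu_{R_2}-\int f\,d\nu_{R_1}\ge\frac12\int_{R_1}^{R_2}\frac{dR}{R^{n+1}}\int_{M_R}(R^2-|X|^2)\,\Delta(f\circ\gamma).
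\end{equation}
We may assume $F\ge0$ on $\K$. Taking $f=F$ and using \eqref{ahlfors}, we find
\begin{equation}\label{finite}
\int_1^\infty\mathbf e(R)\frac{dR}R<\infty.
\end{equation}
Since $\mathbf e(R)\le2^{n-2}\mathbf e(R')$ for $R\le R'\le2R$, it follows that $\mathbf e(R)\to0$.

For any smooth $f$ and large $C$, both $f+C(F+1)$ and $C(F+1)$ are nonnegative and subharmonic along $\gamma$. By \eqref{mvi} their integrals against $\nu_R$ are monotone in $R$, and they are bounded. Thus $\nu_R$ converges weakly to a measure $\nu$ on $\K$.

Lemma \ref{poin} provides sets $S_R$ with at most $Q$ points such that
\[
\int\dist(\cdot,S_R)^2\,d\nu_R\le C\mathbf e(2R)\to0.
\]
Hence the support of $\nu$ has at most $Q$ points. Indeed, among $Q+1$ points of the support, one would always lie at a definite distance from $S_R$.

Choose a smooth $f\ge0$ on $\X$ which, near each point of $\operatorname{supp}\nu$, is the squared Riemannian distance from that point. There is an open set $\mathbb O\supset\operatorname{supp}\nu$ on which $\Hess f$ dominates the metric. By \eqref{comp},
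\[
\Delta(f\circ\gamma)\ge|B|^2-C|B|^21_{\{\gamma\notin\mathbb O\}}.
\]
We have $\nu_R(\K\setminus\mathbb O)\to0$. So H\"older's inequality and Theorem \ref{gehring} give
\[
R^{2-n}\int_{M_R\cap\{\gamma\notin\mathbb O\}}|B|^2\le C\nu_R(\K\setminus\mathbb O)^{\frac\ep{2+\ep}}\,\mathbf e(\lambda R)=o(1)\,\mathbf e(\lambda R).
\]
Insert this in \eqref{mvi} and let $R_2\to\infty$. Since $\int f\,d\nu=0$, we obtain for large $R_1$, with some $c_n>0$,
\[
0\ge-\int f\,d\nu_{R_1}\ge\int_{R_1}^\infty\big(2c_n\mathbf e(R/2)-c_n\mathbf e(\lambda R)\big)\frac{dR}R\ge c_n\int_{R_1/2}^\infty\mathbf e(R)\frac{dR}R.
\]
All integrals here are finite by \eqref{finite}. Therefore $B\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(b)}]
Suppose first that $M$ is complete and $|B|$ is bounded. Then $M$ is minimal by Lemma \ref{minimal}. After passing to the universal cover, we are in the situation of Section \ref{s5}.

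By \eqref{psi} and \eqref{super}, $\bar\psi$ is a nonnegative supersolution on $\R^n$ with infimum zero. Moser's weak Harnack inequality \cite[Theorem 8.18]{gt} gives, for every $z\in\R^n$,
\[
\avint_{D_R(z)}\bar\psi\le C\inf_{D_R(z)}\bar\psi\to0\qquad\text{as }R\to\infty.
\]
The map $p$ is bounded, and by \eqref{psi} it tends to zero uniformly as $\bar\psi\to0$. So the mean of $|p|^2$ on $D_R(z)$ also tends to zero. Theorem \ref{shrink} yields $p\equiv0$, which means $U=\R^n$ and $Du\equiv Z_0$. By Proposition \ref{sheet}, $M$ is the graph of $u$, hence a plane.

Now suppose that the local estimate fails. Then there are submanifolds $M^{(j)}$ and compact intrinsic balls, with centers $q_j$ and radii $R_j$, such that $R_j|B|(q_j)\to\infty$. Let $q_j'$ maximize $(R_j-\dist(q_j,\cdot))|B|$ on the ball. Move $q_j'$ to the origin and dilate by the factor $|B|(q_j')$. This preserves the Gauss image. The new submanifolds have $|B|(q_j')=1$, and $|B|\le2$ on intrinsic balls about $q_j'$ whose radii tend to infinity.

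Locally they are graphs over balls of a fixed size, with uniform $C^2$ bounds. The harmonic map equation for $\gamma$ and elliptic regularity bound all higher derivatives. So a subsequence converges smoothly, in the pointed sense, to a complete immersed submanifold with parallel mean curvature and $|B|\le2$, with $|B|=1$ at the base point. The lifted Gauss maps are $2$-Lipschitz maps into $\K$, so they subconverge as well. The limit contradicts the first part of the proof.

This proves the local estimate. For complete $M$ we let $R\to\infty$.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{high}, \ref{hyp} and Corollary \ref{graph}]
Under the hypotheses of Theorem \ref{high}, the pair $(\gamma,\arg\zeta\circ\gamma)$ takes values in one of the sets $\K$ of Proposition \ref{slit}. So Theorem \ref{main}\,(b) applies.

For $m=1$, with the appropriate orientation, $\zeta=\nu_{n+1}-i\nu_n$. The half-equator in Theorem \ref{hyp} is the set where $\zeta\in(-\infty,0]$. Outside a neighborhood of it, $|\zeta|$ has a positive lower bound, and the principal argument is continuous and bounded. So Theorem \ref{high} applies.

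An entire graph is complete, and on it $\zeta\circ\gamma=(1+i\,\partial f^1/\partial x^n)/\Delta_f$. In Corollary \ref{graph} this has positive real part and modulus at least $1/\beta_0>\frac13$. So Theorem \ref{high} applies again.
\end{proof}

\medskip
\noindent{\bf Final remarks}
\medskip

The hypotheses of Theorems \ref{hyp} and \ref{high} cannot simply be dropped.
\begin{itemize}
\item For $n\ge8$, the graphs of Bombieri-De Giorgi-Giusti \cite{bdg} omit a closed half-equator. So the neighborhood in Theorem \ref{hyp} is needed.
\item The cylinder $S^1\times\R^{n-1}$ has $|\zeta|\equiv1$. So some condition on the argument is needed.
\item For $n\ge4$ and $m\ge3$, a merely positive lower bound for $|\zeta|$ is not enough. This is shown by the smooth graphs of Ding-Yuan \cite{dy}, which are asymptotic to the Lawson-Osserman cone \cite{lo}.
\end{itemize}

Two questions are left open. First, the constant $\frac13$ is inherited from \eqref{jxy}, and we have not narrowed the gap between the slope bound $3$ and the slope $9$ of the Lawson-Osserman cone. Second, we do not know whether Theorem \ref{main} remains true when neither (a) nor (b) is assumed.

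\begin{thebibliography}{99}
\bibitem{bb} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, European Mathematical Society, 2011.
\bibitem{bdg} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969).
\bibitem{co} S. S. Chern and R. Osserman, \emph{Complete minimal surfaces in euclidean $n$-space}, J. Analyse Math. 19 (1967).
\bibitem{cm} T. H. Colding and W. P. Minicozzi II, \emph{A course in minimal surfaces}, Amer. Math. Soc., 2011.
\bibitem{d} Q. Ding, \emph{A Bernstein type theorem for minimal hypersurfaces via Gauss maps}, J. Funct. Anal. 278 (2020).
\bibitem{djx} Q. Ding, J. Jost and Y. L. Xin, \emph{Minimal graphs of arbitrary codimension in Euclidean space with bounded 2-dilation}, arXiv:2109.09383.
\bibitem{dy} W. Ding and Y. Yuan, \emph{Resolving the singularities of the minimal Hopf cones}, J. Partial Differential Equations 19 (2006).
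\bibitem{gm} M. Giaquinta and G. Modica, \emph{Regularity results for some classes of higher order non linear elliptic systems}, J. Reine Angew. Math. 311/312 (1979).
\bibitem{gt} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{gmi} E. Giusti and M. Miranda, \emph{Sulla regolarit\`a delle soluzioni deboli di una classe di sistemi ellittici quasi-lineari}, Arch. Rational Mech. Anal. 31 (1968).
\bibitem{he} R. Hermann, \emph{A sufficient condition that a mapping of Riemannian manifolds be a fibre bundle}, Proc. Amer. Math. Soc. 11 (1960).
\bibitem{hjw} S. Hildebrandt, J. Jost and K.-O. Widman, \emph{Harmonic mappings and minimal submanifolds}, Invent. Math. 62 (1980).
\bibitem{hos} D. Hoffman, R. Osserman and R. Schoen, \emph{On the Gauss map of complete surfaces of constant mean curvature in $\R^3$ and $\R^4$}, Comment. Math. Helv. 57 (1982).
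\bibitem{jx} J. Jost and Y. L. Xin, \emph{Bernstein type theorems for higher codimension}, Calc. Var. Partial Differential Equations 9 (1999).
\bibitem{jxy12} J. Jost, Y. L. Xin and L. Yang, \emph{The regularity of harmonic maps into spheres and applications to Bernstein problems}, J. Differential Geom. 90 (2012).
\bibitem{jxy13} J. Jost, Y. L. Xin and L. Yang, \emph{The Gauss image of entire graphs of higher codimension and Bernstein type theorems}, Calc. Var. Partial Differential Equations 47 (2013).
\bibitem{jxy16} J. Jost, Y. L. Xin and L. Yang, \emph{The geometry of Grassmannian manifolds and Bernstein type theorems for higher codimension}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 16 (2016).
\bibitem{lo} H. B. Lawson and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977).
\bibitem{me} U. Menne, \emph{Weakly differentiable functions on varifolds}, Indiana Univ. Math. J. 65 (2016).
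\bibitem{ms} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973).
\bibitem{mo} J. Moser, \emph{On Harnack's theorem for elliptic differential equations}, Comm. Pure Appl. Math. 14 (1961).
\bibitem{o} R. Osserman, \emph{Proof of a conjecture of Nirenberg}, Comm. Pure Appl. Math. 12 (1959).
\bibitem{rv} E. A. Ruh and J. Vilms, \emph{The tension field of the Gauss map}, Trans. Amer. Math. Soc. 149 (1970).
\bibitem{so} B. Solomon, \emph{On the Gauss map of an area-minimizing hypersurface}, J. Differential Geom. 19 (1984).
\bibitem{st} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton Univ. Press, 1970.
\bibitem{w} M.-T. Wang, \emph{On graphic Bernstein type results in higher codimension}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem{y} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975).
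\end{thebibliography}
\end{document}
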